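\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand\bR{\mathbb{R}}
\newcommand\bM{\mathbb{M}}
\newcommand\bW{\mathbb{W}}
\newcommand\cF{\mathcal{F}}
\newcommand\Div{\operatorname{div}}
\newcommand\esssup{\operatorname*{ess\,sup}}

\begin{document}

\title[Unconditional uniqueness with supercritical drift]
{Unconditional uniqueness for It\^o equations with supercritical
divergence-free drift: the exact range of exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find all $p,q$ such that, for every divergence-free
$b\in L_q(\bR;L_p(\bR^d))$, $d\ge2$, the equation
$dx_t=dw_t+b(t,x_t)\,dt$ is uniquely solvable for almost every
starting point, with no a priori restriction on the solutions.
The answer, for weak and strong solutions alike, is
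$$q\ge2,\qquad p>d,\qquad d/p+1/q\le1 .$$
This range goes far beyond the Ladyzhenskaya--Prodi--Serrin
condition. It contains $L_{d+1}(\bR^{d+1})$ and, for $d=3$, the
energy class. It is also the exact range of uniqueness of
probability solutions of the Fokker--Planck equation. The excluded
point $(q,p)=(\infty,d)$ is critical. For $d\ge3$ we construct an
arbitrarily small divergence-free $b\in C(\bR;L_d)$ for which weak
uniqueness fails at every starting point.
\end{abstract}

\maketitle

\section{Introduction}

Fix an integer $d\ge2$ and write $z=(t,x)$ for the points of
$\bR^{d+1}$. Take a Borel $\bR^d$-valued function $b$ on
$\bR^{d+1}$. This article is about the equation
\begin{equation}\label{sde}
x_t=x_0+w_t+\int_0^tb(s,x_s)\,ds ,
\end{equation}
in which $w_t$ is a $d$-dimensional Wiener process with respect to
a filtration $\{\cF_t\}$ on some probability space. A
\emph{solution} is any continuous adapted process for which, almost
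surely, the integral converges absolutely and \eqref{sde} holds for
all $t\ge0$. Uniqueness in this class is called
\emph{unconditional}. Conditional theorems, in contrast, compare
only solutions that obey some additional estimate.

Along with \eqref{sde} we consider the Fokker--Planck equation
\begin{equation}\label{fp}
\partial_t\rho=\tfrac12\Delta\rho-\Div(b\rho),\qquad t>0 .
\end{equation}
A \emph{probability solution} is a weakly continuous family of
probability measures $\rho_t$, $t\ge0$, which satisfies \eqref{fp}
in the sense of distributions and has
$\int_0^T\!\int|b|\,d\rho_t\,dt<\infty$ for all $T$. By the
superposition principle (D.~Trevisan \cite{Tr}), any such family
consists of the one-dimensional distributions of a solution of
\eqref{sde}. We set $L_{q,p}=L_q(\bR;L_p(\bR^d))$ and denote its
norm by $\|\cdot\|_{q,p}$.

N.V.~Krylov and M.~R\"ockner \cite{KR} established strong
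solvability for $b\in L_{q,p}$ with $d/p+2/q<1$. The critical case
$d/p+2/q=1$ is known as the Ladyzhenskaya--Prodi--Serrin condition.
It was treated for almost all starting points by L.~Beck,
F.~Flandoli, M.~Gubinelli, and M.~Maurelli \cite{BFGM}, and for all
starting points by M.~R\"ockner and G.~Zhao \cite{RZ}, who also
allow $b\in C([0,T];L_d)$, $d\ge3$. Wider critical classes are
covered in Krylov's book \cite{Kr}, which is our starting point, and
by D.~Luo and G.~Zhao \cite{LZ}. In \cite{RZ,LZ} uniqueness is
conditional. The unconditional theorem of \cite[Section 5.2]{Kr}
requires a critical Morrey norm to be small.

In the supercritical range $d/p+2/q>1$ weak uniqueness may fail at a
given starting point (L.~Galeati and M.~Gerencs\'er \cite{GG}).
Solutions still exist if $d/p+1/q\le1$, provided that the inner
integration in the norm is the one with the larger exponent
\cite[Section 1.6]{Kr}. For the usual order and $d/p+1/q<1$ see
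O.~Butkovsky and S.~Gallay \cite{BG}. The case $\Div b=0$ comes from
fluid mechanics and has received the most attention. There one can
construct solutions and prove conditional uniqueness for very rough
$b$; see \cite{ZZ,BCC,GP}. On the other hand, H.~L\"u and
M.~R\"ockner \cite{LR} showed that unconditional weak uniqueness
fails for some divergence-free $b$ whenever $d/p+1/q>1$.
T.~Moerschell and M.~Sorella \cite{MoS} showed, on the torus, that
uniqueness for \eqref{fp} fails if $q<2$. We know of no
unconditional uniqueness theorem for any supercritical space
$L_{q,p}$. The following result settles the question for all
exponents.

\begin{theorem}\label{main}
For $p,q\in[1,\infty]$ the following are equivalent.

(a) We have
\begin{equation}\label{range}
q\ge2,\qquad p>d,\qquad \frac dp+\frac1q\le1 .
\end{equation}

(b) For every divergence-free $b\in L_{q,p}$ and almost every $x$,
equation \eqref{sde} with $x_0=x$ has a strong solution, and every
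solution with the same Wiener process coincides with it.

(c) For every such $b$ and almost every $x$, all solutions with
$x_0=x$ have the same distribution.

(d) For every such $b$ and every probability density $\rho_0$,
equation \eqref{fp} has exactly one probability solution.
\end{theorem}

Here are more precise forms of the two halves of the theorem. Let
$B_r(x)$ be the open ball, $C_r(t,x)=[t,t+r^2)\times B_r(x)$, and
$$
\Sigma=\Big\{z:\liminf_{r\downarrow0}
r^{1-d/p-2/q}\|bI_{C_r(z)}\|_{q,p}>0\Big\},\qquad
\varkappa=(p\vee q)\Big(\frac dp+\frac2q-1\Big).
$$
Under \eqref{range}, for finite $p,q$, we have $\varkappa\le d$. For
$p=q=d+1$ we have $\varkappa=1$.

\begin{theorem}\label{pos}
Let $p,q<\infty$ satisfy \eqref{range}, let $b\in L_{q,p}$, and let
$\Div b\ge-c(t)$, where $0\le c\in L_1(\bR)$.

(i) Equation \eqref{sde} has a solution for every distribution of
$x_0$. If this distribution is absolutely continuous, then all
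solutions have the same distribution and \eqref{fp} has exactly one
probability solution.

(ii) If $(0,x)\notin\Sigma$, all solutions with $x_0=x$ have the
same distribution. The set $\Sigma$ is empty if $\varkappa\le0$.
Otherwise its $\varkappa$-dimensional parabolic Hausdorff measure is
zero.

(iii) For almost every $x$ there is a strong solution with $x_0=x$,
and every solution with the same Wiener process coincides with it.
\end{theorem}

\begin{theorem}\label{neg}
Each of the following two classes contains a compactly supported
divergence-free $b$ such that \eqref{fp} has two probability
solutions with the same bounded initial density, and, for the drift
$b(t-1,x)$, weak uniqueness for \eqref{sde} fails at every starting
point.

(i) The functions which belong to all $L_{q,p}$ with $d/p+1/q>1$,
satisfy $\|b\|_{\infty,d}\le\varepsilon$ for a prescribed
$\varepsilon>0$, and, if $d\ge3$, belong to $C(\bR;L_d)$.

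(ii) The functions which belong to $L_{q,\infty}$ for all $q<2$.
\end{theorem}

These two results imply Theorem \ref{main}. Indeed, Theorem
\ref{neg} covers every pair violating \eqref{range}, and (b) implies
(c) by the Yamada--Watanabe theorem. The positive assertions are
local in time, so $q=\infty$ reduces to finite $q$. If $p=\infty$
and $q\ge2$, weak existence and uniqueness follow from Girsanov's
theorem, and a strong solution is provided by
\cite[Section 6.8]{Kr}.

For $d=3$ the corner $(q,p)=(2,6)$ of \eqref{range} contains all
fields in $L_2(\bR;W^1_2)$. For Leray solutions of the
Navier--Stokes system, uniqueness of trajectories from almost every
point is due to L.~Galeati \cite{Ga}, whose proof uses the system.
By Theorem \ref{main} the energy bound alone suffices for
\eqref{sde}. An application to the planar vorticity equation is
given in Corollary \ref{vort}.

What is new in Theorem \ref{neg} is the critical case $(\infty,d)$.
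It shows that the a priori estimates imposed on solutions in
\cite{RZ,Kr,LZ} cannot in general be dropped. The example in
$L_{\infty,d}$ found in \cite{LZ} is of a different kind: it is
large and weakly well posed, but has no strong solution. The
supercritical assertions of Theorem \ref{neg} are versions of the
results of \cite{LR,MoS}, with short proofs. We do not know whether
an example in $C(\bR;L_2)$ exists for $d=2$, and we do not consider
variable diffusion coefficients.

In Section \ref{s2} we prove an Aleksandrov type estimate up to the
line $d/p+1/q=1$ with the usual order of integration. Section
\ref{s3} contains the main argument. We observe an arbitrary
solution on a single scale $r$, kill it where the drift is rough on
this scale, and show that little mass is lost as $r\downarrow0$.
Theorem \ref{pos} is proved in Sections \ref{s4} and \ref{s5}, and
Theorem \ref{neg} in Section \ref{s6}.

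Some notation is used throughout. We write $\|\cdot\|_p$ for the
norm in $L_p(\bR^d)$, $\|\cdot\|_1$ also for total variation, and
$p'=p/(p-1)$. We put $Q_r(t,x)=(t-r^2,t+r^2)\times B_r(x)$, and omit
centers at the origin. The density of $w_t$ is $G_t$, the gradient
in $x$ is $D$, and $\bM$ is the Hardy--Littlewood maximal operator
in $x$. The letter $N$ stands for finite constants that may vary
from line to line.

\section{An Aleksandrov type estimate in $L_{q,p}$, $d/p+1/q\le1$}
\label{s2}

Introduce the increasing function $\Lambda(A)=A\ln(e+1/A)$,
$\Lambda(0)=0$.

\begin{theorem}\label{alex}
Let $p\in(d,\infty)$ and $x_t=x_0+w_t+\int_0^tb_s\,ds$, where $x_0$
is $\cF_0$-measurable, $b_t$ is progressively measurable, and
$A:=E\int_0^1|b_t|\,dt<\infty$. Then for almost all $t\in(0,1)$ the
distribution $\rho_t$ of $x_t$ has a density, and there is an
$h\ge0$ such that
\begin{equation}\label{dens}
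\|\rho_t\|_{p'}^{p/d}\le Nt^{-1/2}+h(t),\qquad
\int_0^1h(t)\,dt\le N\Lambda(A),
\end{equation}
where $N=N(d,p)$. Hence, if $d/p+1/q\le1$ and $f\ge0$ is Borel,
\begin{align}
E\int_0^1f(t,x_t)\,dt&\le N(1+A)^{d/p}\|f\|_{q,p},\label{occ1}\\
E\int_0^1f(t,x_t)\,dt&\le N\|f\|_{2,p}
+N\Lambda(A)^{d/p}\|f\|_{q,p}.\label{occ2}
\end{align}
\end{theorem}

For $p\ge q$ estimate \eqref{occ1} is the
Aleksandrov--Krylov--Nazarov estimate of \cite[Section 1.1]{Kr}. For
$q>p$ the order of integration there is reversed, which gives a
larger norm. Our proof rests on the following lemma. For a measure
$\rho$ write $\rho^r=G_{r^2}*\rho$.

\begin{lemma}\label{force}
If $\gamma\in(0,1)$ and $\rho$ is a probability measure, then for
all $x$
$$
\int_0^\infty r^{d\gamma}
\big|D\big(G_{r^2}*(\rho^r)^\gamma\big)(x)\big|\,dr\le N(d,\gamma).
$$
\end{lemma}

\begin{proof}
We may take $x=0$. With $g=G_1$ the integrand equals $T(r)/r$, where
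$$
T(r)=\Big|\int yg(y)U_r^\gamma(y)\,dy\Big|,\qquad
U_r(y)=\int g(y-\xi/r)\,\rho(d\xi).
$$
Set $m(r)=\rho(\bar B_r)$, $\omega(s)=s\wedge s^{-1}$, and
$e(r)=\int\omega(|\xi|/r)\,\rho(d\xi)$. Considering $|\zeta|\le1$
and $|\zeta|>1$ separately, we see that
$$
\int|y|g^\gamma(y)\,|g(y-\zeta)-g(y)I_{|\zeta|\le1}|\,dy
\le N\omega(|\zeta|).
$$
Therefore
\begin{equation}\label{Ue}
\int|y|g^\gamma(y)\,|U_r(y)-m(r)g(y)|\,dy\le Ne(r).
\end{equation}
Since $g$ is even, we may replace $U_r^\gamma$ with
$U_r^\gamma-(m(r)g)^\gamma$ in $T(r)$. For $a,c\ge0$ the quantity
$|a^\gamma-c^\gamma|$ is bounded both by $|a-c|^\gamma$ and by
$|a-c|c^{\gamma-1}$. The first bound, Jensen's inequality, and
\eqref{Ue} give $T\le Ne^\gamma$. The second bound and \eqref{Ue}
give $T\le Nem^{\gamma-1}$. Thus $T\le Ne(m+e)^{\gamma-1}$, with
$T=0$ where $e=0$.

For $\xi\ne0$ the definitions imply that
$m(r)+e(r)\ge m(|\xi|)(1\wedge r/|\xi|)$. It follows that
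$$
\int_0^\infty T(r)\,\frac{dr}r\le
N\int m^{\gamma-1}(|\xi|)\,\rho(d\xi)
\int_0^\infty\omega(s)(1\wedge s)^{\gamma-1}\,\frac{ds}s .
$$
The last integral equals $1+1/\gamma$. The one before it is at most
$1/\gamma$, because $\rho\{\xi:m(|\xi|)\le s\}\le s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{alex}]
Estimates \eqref{occ1} and \eqref{occ2} follow from \eqref{dens} by
H\"older's inequality; for \eqref{occ2} note that
$t^{-d/(2p)}\in L_2(0,1)$. For a probability density,
$\|\rho\|_{p'}^p$ decreases in $p$. Hence we may assume that
$p\le d+1$, and also that $A>0$. Put $\gamma=p/d-1\in(0,1/d]$, so
that $p'\ge1+\gamma$.

\emph{Step 1.} Let $j_t(dx)=E(b_t;x_t\in dx)$. Then
$\partial_t\rho_t^r=\frac12\Delta\rho^r_t-\Div j_t^r$. With
$\mathcal I(t,r)=\int(\rho_t^r)^{\gamma-1}|D\rho_t^r|^2dx$ we get
$$
\frac1{1+\gamma}\frac d{dt}\int(\rho^r_t)^{1+\gamma}dx
=-\frac\gamma2\mathcal I(t,r)
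+\int D\big(G_{r^2}*(\rho_t^r)^\gamma\big)\cdot dj_t .
$$
Multiply by $r^{d\gamma}$ and integrate over $t\in(0,1)$ and
$r\in(0,A)$. Since $r^{d\gamma}\int(\rho_0^r)^{1+\gamma}dx\le1$,
Lemma \ref{force} yields
\begin{equation}\label{diss}
\int_0^1h_1(t)\,dt\le NA,\qquad
h_1(t):=\int_0^Ar^{d\gamma}\mathcal I(t,r)\,dr .
\end{equation}

\emph{Step 2.} Fix $t$ and set $X(r)=\|\rho_t^r\|_{p'}$. As
$G_{r^2/4}\le2^dG_{r^2}$, we have
$\|\rho_t^r\|_\infty\le Nr^{-d/p'}X(r/2)\le Nr^{-d/p'}X(r)$. Also
$\partial_r\rho_t^r=r\Delta\rho_t^r$. Therefore
$$
-\partial_rX^{p'}=p'(p'-1)r\int(\rho_t^r)^{p'-2}|D\rho_t^r|^2dx
\le Nr\big(r^{-d/p'}X\big)^{p'-1-\gamma}\mathcal I(t,r).
$$
The power of $r$ on the right is $p-d=d\gamma$. Thus
$-\partial_rX^{p/d}\le Nr^{d\gamma}\mathcal I$. If $h_1(t)<\infty$,
it follows that $\rho_t$ has a density and
\begin{equation}\label{high}
\|\rho_t\|_{p'}^{p/d}\le X^{p/d}(A)+Nh_1(t).
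\end{equation}

\emph{Step 3.} Let $h_2(t)=\int_0^t(t-u+A^2)^{-1}E|b_u|\,du$. Then
$$\int_0^1h_2\,dt\le A\ln(1+A^{-2})\le2\Lambda(A).$$
For $s\in[0,t]$ and $l=(s+A^2)^{1/2}$, Duhamel's formula
$$
\rho_t^A=G_{l^2}*\rho_{t-s}
-\int_{t-s}^t\Div(G_{t-u+A^2}*j_u)\,du
$$
gives $X(A)\le Nl^{-d/p}(1+lh_2(t))$. If $1/h_2(t)\ge A$, take
$l=\min(1/h_2(t),\sqrt{t+A^2})$. Otherwise use
$X(A)\le NA^{-d/p}$. In both cases
$X^{p/d}(A)\le N(t^{-1/2}+h_2(t))$. Together with \eqref{diss} and
\eqref{high} this proves \eqref{dens}.
\end{proof}

From here to the end of Section \ref{s3} we assume that
\begin{equation}\label{red}
d<p<\infty,\qquad q=2\vee\frac p{p-d},
\end{equation}
so that $d/p+1/q\le1<d/p+2/q$. Define
$$
[f]_{s,r}(z)=r^{1-d/p-2/s}\|fI_{C_r(z)}\|_{s,p},\qquad
\delta_rf=[f]_{2,r}+[f]_{q,r}^{q/2}.
$$
The next lemma is a one-scale version of the bound for moderated
drifts in \cite[Chapters 1 and 2]{Kr}. The power $q/2$ will be
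essential when $q>p$.

\begin{lemma}\label{local}
There are $\delta_0\in(0,1]$ and $N$, depending only on $d,p$, with
the following property. Let $x_t=w_t+\int_0^tb_s\,ds$, where $b_t$
is progressively measurable and locally integrable. Let $\tau$ be
the exit time of $(t,x_t)$ from $C_r$. Suppose that $|a|\le1/(4r)$,
$|b_t-a|\le f(t,x_t)$ for $t<\tau$, and
$\delta:=\delta_rf(0)\le\delta_0$. Then
$$
E\int_0^\tau f(t,x_t)\,dt\le N\delta r,\qquad E\tau\ge r^2/N .
$$
\end{lemma}

\begin{proof}
By scaling take $r=1$. Let $\tau_n$ be the minimum of $\tau$ and the
time when $\int_0^t|b_s|\,ds$ reaches $n$. Apply \eqref{occ2} to the
process $w_t+\int_0^{t\wedge\tau_n}(b_s-a)\,ds$ and the function
$(fI_{C_1})(t,x+at)$. We find that $J=E\int_0^{\tau_n}f(t,x_t)\,dt$
is finite and
$$
J\le N[f]_{2,1}(0)+N[f]_{q,1}(0)\Lambda(J)^{d/p}.
$$
Since $\delta\le1$ and $d<p$, this implies $J\le N$. Then
$\Lambda(J)^{d/p}\le NJ^{1-2/q}$, because $d/p>1-2/q$. Young's
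inequality now gives $J\le N\delta$, and we let $n\to\infty$.
Finally,
$P(\tau=1)\ge P(\max_{t\le1}|w_t|<1/4)-4N\delta$,
which shows how to choose $\delta_0$.
\end{proof}

\section{Comparison with equations having smooth drift}\label{s3}

The following estimate holds for every solution and needs no
assumption on $\Div b$.

\begin{theorem}\label{stab}
Assume \eqref{red}. Let $\beta$ be a smooth vector field on
$\bR^{d+1}$, bounded along with its derivatives, and let
$f_0:=|b-\beta|\in L_{2,p}\cap L_{q,p}$. Let $x_t$ be a solution of
\eqref{sde} and $\rho_t$ the distribution of $x_t$. Suppose that the
solution with drift $\beta$ and the same initial distribution has
densities $v_t\le M$, $t\ge0$, where $M\ge1$. Then for all $T>0$ and
$L\ge1$
$$
\|\rho_T-v_T\|_1^2\le N(d,p)\Big(e^{-L/2}
+ML^{d+2}\big(\|f_0\|_{2,p}^2+\|f_0\|_{q,p}^q\big)\Big).
$$
\end{theorem}

\begin{proof}
Choose $\lambda$ so that
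$|\beta(z)-\beta(z')|\le\lambda(|t-t'|\vee|x-x'|)$. Take $r\le1$ so
small that $r\sup|\beta|\le1/4$ and $\lambda r^2\le1$. Set
$f=f_0+\lambda r$ and $\delta=\delta_rf$. Below, $N=N(d,p)$, and
$o(1)$ refers to $r\downarrow0$ with everything else fixed.

\emph{Step 1. The size of $\delta$.} Let $\delta_*(z)$ be the
supremum of $\delta$ over $Q_{Lr}(z)$. We claim that, if
$0\le\phi\le M$ and $\|\phi\|_1\le1$, then
\begin{multline}\label{size}
\int\phi(x)\delta_*^2(t,x)\,dx\le N\lambda^2r^4\|\phi\|_1\\
+NML^d\int_{|t'-t|\le4L^2r^2}
\big(\|f_0(t')\|_p^2+\|f_0(t')\|_p^q\big)\,dt' .
\end{multline}
Indeed,
$\delta^2\le N([f_0]_{2,r}^2+[f_0]_{q,r}^q+\lambda^2r^4)$. Put
$F(t,x)=\int_{B_{2Lr}(x)}f_0^p(t,y)\,dy$. For $s\in\{2,q\}$ and
$z'\in Q_{Lr}(t,x)$,
$$
[f_0]_{s,r}^s(z')\le r^{s-sd/p-2}
\int_{|t'-t|\le4L^2r^2}F^{s/p}(t',x)\,dt' .
$$
Using Jensen's inequality if $s\le p$, and $F\le\|f_0(t')\|_p^p$ if
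$s>p$, we get
$$
\int\phi F^{s/p}(t',\cdot)\,dx
\le NML^dr^{d(1\wedge s/p)}\|f_0(t')\|_p^s .
$$
If $s\le p$, the total power of $r$ is $s-2\ge0$. If $s>p$, then
$s=p/(p-d)$ and the total power is $d-1$. This proves \eqref{size}.
In particular, with $\phi=v_0$,
\begin{equation}\label{init}
E\delta^2(0,x_0)=o(1).
\end{equation}

\emph{Step 2. Killing.} We may work on the canonical path space. Let
$\tau_0=0$ and $z_k=(\tau_k,x_{\tau_k})$, and let $\tau_{k+1}$ be
the first time after $\tau_k$ when $(t,x_t)$ exits from $C_r(z_k)$.
By continuity $\tau_k\to\infty$. Define
$$
\pi_{-1}=1,\qquad
\pi_k=\pi_{k-1}\big(1-\delta^2(z_k)/\delta_0^2\big)_+ .
$$
Then
\begin{equation}\label{pi}
\pi_k\delta^2(z_k)\le\delta_0^2(\pi_{k-1}-\pi_k)
\le\pi_{k-1}\delta^2(z_k).
\end{equation}
Introduce three measures on $\bR^{d+1}$, the sums being over
$k\ge0$:
$$
\mu(\phi)=\sum E\pi_k\int_{\tau_k}^{\tau_{k+1}}\phi(t,x_t)\,dt,
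$$
$$
\nu(\phi)=\sum E\pi_k\phi(z_k),\qquad
\kappa(\phi)=\sum E(\pi_{k-1}-\pi_k)\phi(z_k).
$$
The total mass of $\kappa$ is at most $1$, and
$\delta^2\nu\le\kappa$ by \eqref{pi}. Extend $\rho$ and $v$ by zero
to $t<0$ and regard them as measures on $\bR^{d+1}$. Clearly
$\mu\le\rho$.

Let $K$ be the probability density on $\bR^{d+1}$ proportional to
$$
\exp\big(-\sqrt{1+t^2/r^4}-\sqrt{1+|x|^2/r^2}\big).
$$
Its derivatives are dominated by $K$ times constants depending on
$r$. Moreover, $K(z-\cdot)$ changes by at most a factor $N$ on the
closure of any $C_r(z')$. Put $u=K*\mu$ and $V=K*v$. These functions
are smooth and, for small $r$, positive in light of \eqref{init}.

If $\pi_k>0$, then $\delta(z_k)<\delta_0$. On this event Lemma
\ref{local}, with $a=\beta(z_k)$, applies to the conditional
distribution given $\cF_{\tau_k}$. It yields
\begin{equation}\label{two}
r^2K*\nu\le Nu,\qquad K*(f\mu)\le NrK*(\delta\nu).
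\end{equation}
By the Cauchy--Schwarz inequality and $\delta^2\nu\le\kappa$ we
obtain the key bound
\begin{equation}\label{key}
\big(K*(f\mu)\big)^2\le Nu\,K*\kappa .
\end{equation}

\emph{Step 3. A convex functional.} Set $b_1=K*(b\mu)/u$,
$b_2=K*(\beta v)/V$, and $S(z)=EK(z-z_0)$. For fixed $r$ the
functions $b_i$ are bounded, in the case of $b_1$ by \eqref{two}.
Apply It\^o's formula to $K(z-(t,x_t))$ on each interval
$[\tau_k,\tau_{k+1}]$, multiply by $\pi_k$, and sum by parts. This
gives the first of the equations
\begin{align*}
\partial_tu&=\tfrac12\Delta u-\Div(ub_1)+S-K*\kappa,\\
\partial_tV&=\tfrac12\Delta V-\Div(Vb_2)+S ;
\end{align*}
the second is the mollified equation for $v$. Consider
$$
H=\frac{(u-V)^2}{u+V}=V\Phi(s),\qquad s=\frac uV,\qquad
\Phi''(s)=\frac8{(1+s)^3}.
$$
We have $H_u=1-4/(1+s)^2\ge-3I_{u<V}$ and $H_u+H_V\le0$. Integration
by parts, justified by the bounds on the derivatives of $K$, leads
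to
\begin{align*}
\frac d{dt}\int H\,dx
&\le\int\Big(\Phi''(s)\big[u(b_1-b_2)\cdot Ds-\tfrac12V|Ds|^2\big]
+3I_{u<V}K*\kappa\Big)dx\\
&\le\int\Big(4(u\wedge V)|b_1-b_2|^2+3I_{u<V}K*\kappa\Big)dx .
\end{align*}
By the Cauchy--Schwarz inequality, $(u\wedge V)|b_1-b_2|^2$ at $z$
does not exceed
$$
3\Big(1\wedge\frac Vu\Big)\frac{(K*(f_0\mu))^2}u
+3\int K(z-z')|\beta(z')-\beta(z)|^2\,(\mu+v)(dz').
$$
The integral of the second term over
$\Pi=(-\infty,T)\times\bR^d$ is $o(1)$. To the first term we apply
\eqref{key}. Since $\int H\,dx\to0$ as $t\to-\infty$, we arrive at
\begin{equation}\label{H}
\int H(T,x)\,dx\le N\int_\Pi\Big(1\wedge\frac Vu\Big)
K*\kappa\,dz+o(1).
\end{equation}

\emph{Step 4. The lost mass.} We split
$$K*\kappa(z)=\sum E(\pi_{k-1}-\pi_k)K(z-z_k)$$
into three parts. The term with $k=0$ has integral $o(1)$ by
\eqref{pi} and \eqref{init}. The part where $z_k\notin Q_{Lr}(z)$
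has integral at most $Ne^{-L/2}$, because $\kappa$ has mass at most
$1$. If $k\ge1$ and $z_k\in Q_{Lr}(z)$, then by \eqref{pi}
$$
(\pi_{k-1}-\pi_k)K(z-z_k)\le N\delta_*^2(z)\pi_{k-1}K(z-z_{k-1}).
$$
Hence the remaining part is at most
$N\delta_*^2K*\nu\le Nr^{-2}\delta_*^2u$. The factor $V/u$ in
\eqref{H} replaces the unknown $u$ with $V\le M$. By \eqref{size},
$$
r^{-2}\int_\Pi\delta_*^2V\,dz\le
NML^{d+2}\big(\|f_0\|_{2,p}^2+\|f_0\|_{q,p}^q\big)+o(1).
$$

Finally, at time $T$ the functions $K*\rho\ge u$ and $V$ have the
same integral. Therefore, at this time,
$$
\|K*\rho-V\|_1=2\|(V-K*\rho)_+\|_1\le2\|u-V\|_1
\le2\Big(2\int H\,dx\Big)^{1/2}.
$$
As $r\downarrow0$ they converge weakly to $\rho_T$ and $v_T$. Lower
semicontinuity of total variation completes the proof.
\end{proof}

\section{Uniqueness of weak solutions}\label{s4}

\begin{proof}[Proof of Theorem \ref{pos} (i), (ii)]
\emph{The set $\Sigma$.} If $\varkappa\le0$, it is obviously empty.
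Let $\varkappa>0$. The set function
$\Gamma\mapsto\|bI_\Gamma\|_{q,p}^{p\vee q}$ is superadditive. This
follows from $\sum a_i^{q/p}\le(\sum a_i)^{q/p}$ if $q\ge p$, and
from the reverse Minkowski inequality in $L_{q/p}$ if $q\le p$.

Consider the set where the lower limit defining $\Sigma$ exceeds
$\varepsilon$, and take $r_0\le1$. Vitali's lemma provides disjoint
$Q_{r_i}(z_i)$, $r_i<r_0$, with union $\Gamma$, such that the
$Q_{5r_i}(z_i)$ cover this set and
$$
\sum r_i^\varkappa\le
\big(\varepsilon^{-1}\|bI_\Gamma\|_{q,p}\big)^{p\vee q}.
$$
Since $\varkappa\le d$, the volume of $\Gamma$ is $O(r_0^2)$. Hence
the right-hand side tends to zero with $r_0$, as required. In
particular, $(0,x)\notin\Sigma$ for almost all $x$.

The remaining assertions are local in time, so we assume that $b=0$
for $t\notin[0,T]$. We may then decrease $q$ to achieve \eqref{red},
which does not enlarge $\Sigma$. Let $\beta_n$ be mollifications of
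$b$ in $(t,x)$. They converge to $b$ in $L_{2,p}\cap L_{q,p}$.

\emph{Existence.} Let $x_t$ be a solution with drift $b$ or
$\beta_n$. Switch the drift off when its variation reaches a given
level, and let $A$ be the expected variation. By \eqref{occ1} and
scaling, $A\le N(1+A)^{d/p}$, so $A\le N$. Sending the level to
infinity and using \eqref{occ1} again, we get
\begin{equation}\label{kry}
E\int_0^Tf(t,x_t)\,dt\le N\|f\|_{q,p},
\end{equation}
with $N$ independent of $n$ and of the solution. In particular,
$x_t$ has a density for almost all $t$, and its distributions form a
probability solution of the corresponding equation \eqref{fp}.

Let $x^n$ be the solution with drift $\beta_n$. By \eqref{kry},
$E\int_0^T|\beta_n-\beta_m|(t,x^n_t)\,dt\to0$ as $n,m\to\infty$,
while each $\beta_m$ is bounded and continuous. Hence the
distributions of $(x^n,w)$ are tight, and every limit point
satisfies \eqref{kry} and \eqref{sde}.

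\emph{Absolutely continuous initial data.} First let the initial
density be bounded by $M_0$. By the maximum principle the densities
$v^n_t$ of $x_t^n$ are bounded by $M_0\exp\int c\,dt$. In Theorem
\ref{stab} take $\beta=\beta_n$, and let $n\to\infty$ and then
$L\to\infty$. For every solution and every $t$ we obtain
\begin{equation}\label{conv}
\|\rho_t-v_t^n\|_1\to0 .
\end{equation}
Thus $\rho_t$ is bounded and does not depend on the solution. The
same holds for any initial time.

Suppose that two solutions have the same distribution of
$(x_{t_1},\dots,x_{t_k})$, $t_1<\dots<t_k$. Multiply both
probabilities by one and the same bounded, nonnegative, normalized
function of this vector. After time $t_k$ we get two solutions with
a common bounded initial density. Their distributions at any
$t_{k+1}>t_k$ therefore agree. By induction, all finite-dimensional
distributions coincide.

An unbounded density $\rho_0$ is handled by conditioning on the
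events $\{k\le\rho_0(x_0)<k+1\}$. Uniqueness for \eqref{fp} follows
from the superposition principle. This proves (i).

\emph{A fixed starting point.} Let $(0,x)\notin\Sigma$, say $x=0$.
By H\"older's inequality there are $r_j\to0$ and
$0<\theta_j\to0$ with $\delta_{r_j}|b|(0)\le\theta_j$. Drop the
index $j$, take a solution, and let $\tau$ be its exit time from
$C_r$. Lemma \ref{local} gives
$$
E\int_0^\tau|b(t,x_t)|\,dt\le N\theta r,\qquad\text{whence}\qquad
P(\tau\le\theta r^2)\le N\theta .
$$
Duhamel's formula for the process whose drift is switched off at
$\tau$ shows that
$$
\|\rho_t-G_t\|_1\le2P(\tau\le t)
+N\int_0^t(t-s)^{-1/2}E|b(s,x_s)|I_{s<\tau}\,ds .
$$
So the mean value of $\|\rho_t-G_t\|_1$ over $(0,\theta r^2)$ is at
most $N\sqrt\theta$.

Given two solutions, we can thus find $t_j\downarrow0$ at which they
have densities $\rho_{t_j},\rho'_{t_j}$ with
$\|\rho_{t_j}-\rho'_{t_j}\|_1\to0$. Reweight both solutions by
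functions of $x_{t_j}$ so that the density becomes
$\rho_{t_j}\wedge\rho'_{t_j}$, and use (i). We see that the
distributions of the two paths on $[t_j,\infty)$ differ in variation
by at most $\|\rho_{t_j}-\rho'_{t_j}\|_1$. Letting $j\to\infty$
proves (ii).
\end{proof}

\begin{corollary}\label{vort}
Let $d=2$. For any probability measure $\rho_0$, the vorticity
equation, that is \eqref{fp} with
$b(t,\cdot)=(2\pi)^{-1}x^\perp|x|^{-2}*\rho_t$ (a.e.), has at most
one probability solution.
\end{corollary}

\begin{proof}
The superposition principle and \eqref{dens} with $p=3$ give
$\int_0^T\|\rho_t\|_{3/2}^{3/2}\,dt<\infty$. By the
Hardy--Littlewood--Sobolev inequality,
$\|b(t)\|_3\le N\|\rho_t\|_{6/5}\le N\|\rho_t\|_{3/2}^{1/2}$. Thus
$bI_{(0,T)}\in L_{3,3}$, and Theorem \ref{pos} applies from any time
$s$ at which $\rho_s$ has a density. Split this density into bounded
pieces and use \eqref{conv}. Nash's estimate for smooth
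divergence-free drifts gives $\|\rho_t\|_\infty\le N/(t-s)$. Hence
$b$ is bounded away from $t=0$, and
$\rho\in C((0,\infty);L_1\cap L_\infty)$ by Duhamel's formula.
Solutions of this class, bounded in $L_1$, are determined by the
initial measure according to I.~Gallagher and T.~Gallay \cite{GaGa}.
\end{proof}

\section{Strong solutions}\label{s5}

We keep the assumptions of Theorem \ref{pos} and suppose that $b=0$
for $t\notin[0,T]$. Then $b\in L_{2,p}$ with $2\le d<p<\infty$. We
use A.~Zvonkin's transformation \cite{Zv}, truncated because its
gradient may be unbounded.

For $J=[s_0,s_1]\subset[0,T]$ and $\bR^d$-valued $f\in L_{2,p}$ set
$$
u^f(t)=\int_t^{s_1}G_{s-t}*f(s)\,ds,\qquad t\in J .
$$
Then $\partial_tu^f+\frac12\Delta u^f+f=0$. H\"older's inequality
and maximal regularity \cite{Kr01} give, on $J\times\bR^d$,
\begin{equation}\label{maxreg}
\sup|u^f|+\|Du^f\|_{2,p}+\|D^2u^f\|_{2,p}
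\le N(d,p,T)\|fI_J\|_{2,p}.
\end{equation}
Let $\bW$ be the distribution of $x+w_\cdot$ under $dx\times P$.

\begin{lemma}\label{cap}
For $\eta>0$ let $\Gamma$ be the set of paths for which
$(\bM|Du^f|)(t,x_t)>\eta$ on a subset of $J$ of positive measure.
Then $\bW(\Gamma)\le N(d,p,T)\eta^{-p}\|fI_J\|_{2,p}^p$.
\end{lemma}

\begin{proof}
Write $u=u^f$ and $\Xi(x)=\esssup_{t\in J}|Du(t,x+w_t)|$. If
$f\in C_0^\infty$, then by It\^o's formula
$$
D_iu(t,x+w_t)=\int_t^{s_1}D_if(s,x+w_s)\,ds
-\int_t^{s_1}DD_iu(s,x+w_s)\,dw_s .
$$
The first integral is the difference of the backward and forward
integrals of $f(s,x+w_s)$ with respect to $w^i$. The measure $\bW$
is invariant under time reversal, which turns the backward integral
into an It\^o integral (this device is due to T.~Lyons and W.~Zheng
\cite{LyZ}). The Burkholder--Davis--Gundy and Minkowski inequalities
and \eqref{maxreg} now give
$$
E\|\Xi\|_p^p\le NE\int\Big(\int_J(|f|^2+|D^2u|^2)(s,x+w_s)\,ds
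\Big)^{p/2}dx\le N\|fI_J\|_{2,p}^p .
$$
By Fatou's lemma the resulting bound extends to all $f$. Almost
surely, for almost all $t$ we have
$(\bM|Du|)(t,x+w_t)\le\bM\Xi(x)$. It remains to use the boundedness
of $\bM$ in $L_p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pos} (iii)]
Let $x_t,y_t$ be solutions with the same Wiener process and with
$x_0=y_0$ having density $G_1$. By \eqref{conv} their densities are
bounded, so that
\begin{equation}\label{sq}
E\int_0^T\big(|\phi(t,x_t)|^2+|\phi(t,y_t)|^2\big)\,dt
\le N\|\phi\|_{2,p}^2 .
\end{equation}
Taking $\phi=b$, we see from Girsanov's theorem that their common
distribution is absolutely continuous with respect to $\bW$.

Fix $J$, and let $\chi$ be the radial retraction of the space of
$d\times d$ matrices onto its unit ball. The mapping
$$f\mapsto\big(b+\chi(Du^f)b\big)I_J$$
sends the weakly compact convex set $\{|f|\le2|b|I_J\}\subset
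L_{2,p}$ into itself. It is weakly continuous there. Indeed, if
$f_n\to f$ weakly, then $u^{f_n}\to u^f$ pointwise, and
$Du^{f_n}\to Du^f$ locally in $L_2$ by \eqref{maxreg} and
interpolation. The Schauder--Tychonoff theorem provides a fixed
point $f$. Put $u=u^f$.

By \eqref{maxreg}, \eqref{sq}, and approximation of $f$, It\^o's
formula applies to $\xi_t=x_t+u(t,x_t)$ and gives
$$
d\xi_t=dw_t+Du(t,x_t)\,dw_t+\big((Du-\chi(Du))b\big)(t,x_t)\,dt .
$$
The same is true of $\xi'_t=y_t+u(t,y_t)$. Recall that for a Sobolev
function $g$, off a set of measure zero,
$$
|g(x)-g(y)|\le N_0|x-y|\big(\bM|Dg|(x)+\bM|Dg|(y)\big).
$$
Take $\eta=1\wedge(4N_0)^{-1}$. Let $\tau\le s_1$ be the infimum of
$t\in J$ such that one of our processes has spent positive time in
$\{\bM|Du|>\eta\}$ during $[s_0,t]$, with $\tau=s_1$ if there is no
such $t$.

For almost all $t\in(s_0,\tau)$ both drift terms vanish and
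$|x_t-y_t|\le2|\xi_t-\xi_t'|$. Hence $\xi-\xi'$ is a local
martingale on $[s_0,\tau]$, and the derivative of its quadratic
variation is at most
$$
N\big(\bM|D^2u|(t,x_t)+\bM|D^2u|(t,y_t)\big)^2|\xi_t-\xi'_t|^2 .
$$
The factor of $|\xi_t-\xi_t'|^2$ is integrable by \eqref{sq}.
Consequently, on $\{x_{s_0}=y_{s_0}\}$ we have $\xi=\xi'$ and $x=y$
up to $\tau$. Moreover, $\tau=s_1$ unless one of the two paths
belongs to the set $\Gamma=\Gamma_J$ of Lemma \ref{cap}.

Split $[0,T]$ into $n$ intervals $J$ with equal values of
$\|bI_J\|_{2,p}$. The union of the sets $\Gamma_J$ has $\bW$-measure
at most $Nn^{1-p/2}$, which tends to zero. By absolute continuity
$x_\cdot=y_\cdot$ almost surely.

The Yamada--Watanabe theorem now gives a nonanticipating Borel $F$
with $x_\cdot=F(x_0,w_\cdot)$. For almost every $x$, the process
$F(x,w_\cdot)$ is a strong solution starting at $x$, and
$(0,x)\notin\Sigma$. Let $y_\cdot$ be any solution starting at such
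an $x$. Its Wiener process is a function of $y_\cdot$. Hence, by
(ii), the pair $(y_\cdot,w_\cdot)$ has the same distribution as
$(F(x,w_\cdot),w_\cdot)$, so that $y_\cdot=F(x,w_\cdot)$.
\end{proof}

\section{Examples of nonuniqueness}\label{s6}

We begin with two remarks about a divergence-free $b\in L_{1,1}$
vanishing for $t<0$. First, for any probability density
$\rho_0\le M$, equation \eqref{fp} has a probability solution with
$\rho_t\le M$. It is obtained by mollifying $b$ and passing to a
weak limit.

Second, suppose that \eqref{fp} has two probability solutions with
the same initial density. Lift them to solutions of \eqref{sde} and
condition on $x_0=y$. We get measurable families $P^1_y,P^2_y$ of
distributions of solutions, which differ on a set of $y$ of positive
Lebesgue measure. By the first remark, with $\rho_0=G_1$, they can
be extended to almost all $y$. Now run a Wiener process from any $x$
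for unit time and continue it according to $P^1_y$ or $P^2_y$. This
produces two solutions with drift $b(t-1,x)$ and different
distributions. Thus in Theorem \ref{neg} we need only deal with
\eqref{fp}.

For assertion (i) we use convex integration. Moving concentrated
densities were used for transport equations by S.~Modena and
G.~Sattig \cite{MS}, and positive solutions were constructed by
E.~Bru\'e, M.~Colombo, and C.~De~Lellis \cite{BCD}; see also
\cite{LR}. In $L_{\infty,d}$ the diffusion term is not a small
error. We exploit the fact that, on average, it is orthogonal to the
transport term. As a result, a perturbation of size $\eta$ removes a
fraction of order $\eta^2$ of the error.

Call $(\rho,b,R)$ a \emph{triple} if $\rho$ is continuous and
positive on $[0,1]\times\bR^d$, $\rho\in C([0,1];L_1)$,
$\|\rho_t\|_1=1$, the field $b$ is bounded and divergence free,
$R\in L_{1,1}$, both fields vanish outside $[0,1]\times B_1$, and
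$$
\partial_t\rho=\tfrac12\Delta\rho-\Div(b\rho+R).
$$
Fix $\psi\in C_0^\infty(B_1)$ with $\|\psi\|_2=1$, and put
$\mathsf I=\|D\psi\|_2^2$ and $\phi_l(x)=l^{-d}\psi^2(x/l)$. For a
unit vector $e$ let $W_e\in C_0^\infty(B_2)$ be divergence free and
equal to $e$ on $B_1$. We take all $W_e$ to be rotations of one
field.

\begin{lemma}\label{step}
Given a triple, $\eta\in(0,1]$, and $\varepsilon>0$, there are a
continuous compactly supported divergence-free field $\beta$ and a
set $\mathcal T\subset(0,1)$ with the following properties. We have
$\beta(t)=0$ for $t\notin\mathcal T$. The measure of $\mathcal T$
and the volume of the support of each $\beta(t)$ are at most
$\varepsilon$. Further,
$$
\|\beta\|_{\infty,d}\le N(d)\eta,\qquad
\|\beta\|_{q,p}\le\varepsilon\quad\text{if}\quad
d/p+1/q\ge1+\varepsilon .
$$
Finally, for either of the choices $b'=b+\beta$ and
$b'=bI_{t\notin\mathcal T}+\beta$, there is a triple $(\rho',b',R')$
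such that $\rho'_0=\rho_0$, $\rho'_1=\rho_1$,
$\sup_t\|\rho'_t-\rho_t\|_1\le\varepsilon$, and
$$
\|R'\|_{1,1}\le\frac{\|R\|_{1,1}}{\sqrt{1+\eta^2/\mathsf I}}
+\varepsilon,\qquad
\|b'\rho'-b\rho\|_{1,1}\le\frac{\eta^2}{\mathsf I}\|R\|_{1,1}
+\varepsilon .
$$
\end{lemma}

\begin{proof}
We choose, in this order, a small $\varepsilon'$, a small $L$, a
large $n$, and a small $l$.

\emph{Step 1. Decomposing the error.} Approximate $R$ by a finite
sum of terms $I_{J}(t)g(x)e$ with disjoint supports, where $J$ is an
interval, $0\le g\in C_0^\infty(B_1)$, and $|e|=1$. Replace each $g$
with its average along a short segment of length $L$ in the
direction $e$, and then split $g$ by a partition of unity. We get a
finite sum
$$
\bar R=\sum_jI_{J_j}(t)\,e_j\int_0^Lg_j(x-se_j)\,ds
$$
such that
\begin{equation}\label{dec}
\|R-\bar R\|_{1,1}\le\varepsilon',\qquad
\sum_j|J_j|L\|g_j\|_1\le\|R\|_{1,1}+\varepsilon' .
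\end{equation}
Here $0\le g_j\in C_0^\infty(B_{\varepsilon'L}(a_j))$, and the sets
$B_{\varepsilon'L}(a_j)+[0,L]e_j$ lie in $B_1$. With
$\hat g_j=g_j(\cdot-Le_j)$ we have
$\Div\bar R=\sum I_{J_j}(g_j-\hat g_j)$.

\emph{Step 2. Transfers.} Set $U=\eta+\mathsf I/\eta$. Divide each
$J_j$ into $n$ equal parts. Inside each part choose a closed
interval of length $2l^2+Ll/U$, called a window. For small $l$ all
windows, for all $j$, can be taken disjoint. Let $\mathcal T$ be
their union.

Consider a window belonging to $j$. Drop the index $j$ in $a_j,e_j$,
and put $g=g_j|J_j|/n$ and $m=\|g\|_1$. Let
$\alpha^1,\gamma,\alpha^2$ be continuous piecewise linear functions
of $t$ that change only in this window, one after another, as
follows.

First $\alpha^1$ grows from $0$ to $1$ in time $l^2$. Then $\gamma$
moves from $a$ to $a+Le$ with speed $U/l$. Finally $\alpha^2$ grows
from $0$ to $1$ in time $l^2$. In the window define
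$$
\theta=m(\alpha^1-\alpha^2)\phi_l(x-\gamma),\qquad
\beta=\frac\eta l(\alpha^1-\alpha^2)W_e\Big(\frac{x-\gamma}l\Big).
$$
For $2l<\varepsilon'L$ there is an integrable field $X$, supported
in $\bar B_{\varepsilon'L}(a)$, with
$\Div X=g-m\phi_l(\cdot-a)$ and $\|X\|_1\le2\varepsilon'Lm$. It is
defined by
$$
\int X\cdot\zeta\,dx=\iint g(y)\phi_l(y'-a)\int_0^1
(y'-y)\cdot\zeta\big(y+s(y'-y)\big)\,ds\,dy\,dy' .
$$
In the window put $Y=\dot\alpha^1X-\dot\alpha^2X(\cdot-Le)$. Outside
$\mathcal T$ let $\theta,\beta,Y$ vanish.

We have $\|\beta\|_{\infty,d}\le\eta\|W_e\|_d$ and
$\|\beta\|_{q,p}\le Nl^{d/p+1/q-1}$, with $N$ independent of
$l,p,q$. Hence $\beta$ and $\mathcal T$ have the required properties
for small $l$.

\emph{Step 3. The new triple.} Let $A_j(t)=|J_j\cap[0,t]|$. Let
$A^i_j$ be $|J_j|/n$ times the sum of the functions $\alpha^i$ over
the windows belonging to $j$. Then $|A_j-A_j^i|\le1/n$, and
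$A_j=A^i_j$ at $t=0,1$. Define
$$
\vartheta=\sum_j\big[(A_j-A_j^1)g_j-(A_j-A_j^2)\hat g_j\big],\qquad
\rho'=\rho+\vartheta+\theta .
$$
Uniformly in $t$ and $l$, the quantities $|\vartheta|$,
$|D\vartheta|$, and $\|\theta(t)\|_1$ are $O(1/n)$. Since
$\theta\ge0$ and $\rho$ is bounded away from zero on
$[0,1]\times B_1$, we have $\rho'>0$ for large $n$. Direct
differentiation gives
$$
\partial_t(\vartheta+\theta)=\Div(\bar R-Y-\theta\dot\gamma).
$$
Thus $(\rho',b',R')$ is a triple if
$$
R'=(R-\bar R)+Y+\tfrac12D\vartheta+(b\rho-b'\rho'+\beta\theta)
+\big(\theta\dot\gamma-\beta\theta+\tfrac12D\theta\big).
$$

By \eqref{dec} the sum of $Lm$ over all windows is at most
$\|R\|_{1,1}+\varepsilon'$. Therefore the first three terms of $R'$
are as small as we like in $L_{1,1}$. So is the fourth, since its
norm is at most
$$
\sup|b|\big(\sup_t\|\rho'_t-\rho_t\|_1+|\mathcal T|\big)
+\|\beta(\rho+\vartheta)\|_{1,1}.
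$$

Consider the last term. The intervals of length $l^2$ contribute
$O(l)$ to its norm. While $\gamma$ moves, its norm in $L_1(\bR^d)$
equals
$$
\frac ml\int|\psi|\,|(U-\eta)\psi e+D\psi|\,dx
\le\frac ml\sqrt{(U-\eta)^2+\mathsf I},
$$
by the Cauchy--Schwarz inequality and $\int\psi D\psi\,dx=0$. The
motion lasts $Ll/U$, and
$$
U^{-1}\sqrt{(U-\eta)^2+\mathsf I}=(1+\eta^2/\mathsf I)^{-1/2}.
$$
Summing over the windows gives the estimate of $R'$. In the same way
$\|\beta\theta\|_{1,1}\le(\eta/U)\sum Lm+O(l)$, and
$\eta/U\le\eta^2/\mathsf I$. Together with the bound on the fourth
term, this gives the estimate of $b'\rho'-b\rho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{neg} (i)]
Choose $Z\in C_0^\infty(B_1;\bR^d)$ so that $\zeta=\Div Z$ satisfies
$\max\zeta>1$ and $\zeta>-G_{1+t}$ for $t\in[0,1]$. This is possible
because every function in $C_0^\infty(B_1)$ with zero integral is
such a divergence. Start with the triple
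$$
\rho^{(1)}=G_{1+t}+t\zeta,\qquad b_1=0,\qquad
R_1=-Z+\tfrac t2D\zeta .
$$
Apply Lemma \ref{step} repeatedly, with $\eta_k=\eta k^{-1/2}$ and
$\varepsilon_k\le2^{-k}$. We get triples $(\rho^{(k)},b_k,R_k)$ and
fields $\beta_k$. For a constant $c_0=c_0(d)>0$,
$$
\|R_{k+1}\|_{1,1}\le(1-c_0\eta_k^2)\|R_k\|_{1,1}+\varepsilon_k .
$$
Hence $\|R_k\|_{1,1}$ converges and
$\sum\eta_k^2\|R_k\|_{1,1}<\infty$. As $\sum\eta_k^2=\infty$, the
limit is zero.

It follows that $\rho^{(k)}\to\rho$ in $C([0,1];L_1)$ and that
$b_k\rho^{(k)}$ converges in $L_{1,1}$. The fields $b_k$ converge
almost everywhere to some $b$, because $\sum|\mathcal T_k|<\infty$.
They are dominated by $\sum|\beta_k|$, which belongs to all
$L_{q,p}$ with $d/p+1/q>1$. Thus $b$ belongs to these spaces,
$\Div b=0$, and the limit of $b_k\rho^{(k)}$ is $b\rho$. Continued
by the heat flow, $\rho$ is a probability solution of \eqref{fp}.
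Since $\sup\rho_1>1>\sup\rho_0$, it differs from the solution
bounded by $\sup\rho_0$.

It remains to estimate the $L_d$-norm. If $d=2$, use the second
choice of $b'$ at every step. Then $\|b\|_{\infty,d}\le N\eta$.

If $d\ge3$, use the first choice. Take $\varepsilon_k$ so small
that, for all $i\le k$ and all $t$, the $L_d$-norm of
$(b_k-b_i)(t)$ over the support of $\beta_k(t)$ is at most $\eta_k$.
Integrating separately over this support and its complement, we get
$$
\|(b_{k+1}-b_i)(t)\|_d^d\le\|(b_k-b_i)(t)\|_d^d+N\eta_k^d .
$$
Since $\sum k^{-d/2}<\infty$, the sequence $b_k$ is Cauchy in
$C(\bR;L_d)$, and again $\|b\|_{\infty,d}\le N\eta$. The number
$\eta$ is at our disposal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{neg} (ii)]
As in \cite{MoS}, we use a fast unmixing flow, an idea going back to
N.~Depauw \cite{De}. Let $i(n)=1$ for odd $n$ and $i(n)=2$ for even
$n$. Let $\sigma_n(x)\in\{0,1\}$ be the parity of
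$\lfloor2^nx^{i(n)}\rfloor$. Put $h_n=4^{-n}n^{-6}$ and
$t_n=2\sum_{k\ge n}h_k$. On the first and second halves of
$(t_{n+1},t_n]$ take, respectively, the shear flows
$$
2^{-n-1}h_n^{-1}\sigma_n(x)e_{i(n+1)},\qquad
2^{-n}h_n^{-1}\sigma_{n+1}(x)e_{i(n)},
$$
where $e_i$ are the basis vectors. Each of them has the form
$(D_2\Psi,-D_1\Psi,0,\dots,0)$ with a Lipschitz $\Psi$ vanishing at
the origin. Multiply $\Psi$ by a fixed smooth cutoff function equal
to $1$ on $\mathcal O=(-1,2)^d$. This defines a compactly supported
divergence-free $b$, equal to zero for $t\notin(0,t_1]$. For $q<2$,
$$
\|b\|_{q,\infty}^q\le N\sum2^{n(q-2)}n^{6(q-1)}<\infty .
$$

In the absence of noise, the first shear adds $\sigma_n$ to
$\sigma_{n+1}$ modulo $2$, and the second adds the new value of
$\sigma_{n+1}$ to $\sigma_n$. Hence
$$\sigma_n(x_{t_n})=\sigma_{n+1}(x_{t_{n+1}}).$$
This equality persists for a solution of \eqref{sde} staying in
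$\mathcal O$ under two conditions. The oscillation of $w$ on
$[t_{n+1},t_n]$ should be less than $2^{-n}n^{-2}$, and the first
two coordinates of $x_{t_{n+1}}$ should be farther than this from
$2^{-n-1}\mathbb Z$. If the density of $x_{t_{n+1}}$ is at most $2$,
the probability of staying in $\mathcal O$ and violating one of
these conditions is at most $Nn^{-2}$.

For $k=0,1$ start a solution at time $t_n$ with density
$2I_{[0,1]^d}I_{\sigma_n=k}$, keeping its densities bounded by $2$.
The probability of leaving $\mathcal O$ before $t_m$ tends to zero
as $m\to\infty$, uniformly in $n>m$. Consequently there is an $m$
such that $P(\sigma_m(x_{t_m})=k)\ge2/3$ for all $n>m$.

Since $b\in L_{1,\infty}$, the densities are tight and weakly
equicontinuous in $t$. Along a subsequence $n\to\infty$ they
converge to a probability solution $\rho^k\le2$ of \eqref{fp} with
$\rho^k_0=I_{[0,1]^d}$ and $\rho^k_{t_m}(\sigma_m=k)\ge2/3$. The two
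solutions are different, and the theorem is proved.
\end{proof}

\end{document}
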